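\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\CP{{\bf CP}}
\def\Fix{{\rm Fix}}
\def\id{{\rm id}}
\def\ep{\varepsilon}
\def\vf{\varphi}
\def\hb{\hfill\vrule height0.18cm width0.14cm}

\title{Growth of periodic orbits of Hamiltonian diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it We prove that a non-degenerate Hamiltonian diffeomorphism of $\CP^d$ either has exactly $d+1$ periodic points, or has at least $ck^2/\log k$ periodic orbits of period at most $k$ for all large $k$. The same lower bound holds, with no non-degeneracy assumption, for the orbits of non-zero action of every compactly supported Hamiltonian diffeomorphism of $\R^{2n}$ other than the identity. In the second case the bound holds even for the number of distinct actions, and for this count the exponent $2$ is optimal.}
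\end{abstract}

{\bf Running head}: Growth of Hamiltonian periodic orbits

\section{Introduction and main results}

Our subject is the rate at which periodic orbits of a Hamiltonian diffeomorphism appear as the period grows. We begin with the quantities to be estimated.

\medskip
{\bf Definition 1.1.} {\it Let $\vf$ be the time-one map of the flow $\vf_s$ of a smooth Hamiltonian $H_s$ which is $1$-periodic in $s$. An {\rm orbit of minimal period $k$} is a set $\{x,\vf(x),\ldots,\vf^{k-1}(x)\}$ of $k$ distinct points with $\vf^k(x)=x$. Let $n_\vf(k)\in\N\cup\{0,\infty\}$ be the number of such orbits, and put
$$N_\vf(k)=n_\vf(1)+\cdots+n_\vf(k).$$
A fixed point $x$ is {\rm non-degenerate} if $1$ is not an eigenvalue of $d\vf(x)$. The map $\vf$ is {\rm non-degenerate} if all fixed points of all its iterates are non-degenerate.

If $H$ is compactly supported in $\R^{2n}=\C^n$, the {\rm action} of $x\in\Fix(\vf^k)$ is the integral of $H_s\,ds-\frac12\langle iz,dz\rangle$ along the loop $\vf_s(x)$, $0\le s\le k$. Let $A_\vf(k)$ be the number of pairs $(l,a)$ such that $l\le k$ and $a\ne0$ is the action of an orbit of minimal period $l$.}

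\medskip
Thus $A_\vf(k)$ is a lower bound for the number of orbits of non-zero action and period at most $k$.

In dimension two, quadratic growth is the classical benchmark. W.~Neumann \cite{Neu} derived it from the Poincar\'e--Birkhoff theorem for twist maps. B.~Albach \cite{Alb} recently proved that closed geodesics on reversible Finsler $2$-spheres have growth exponent at least two. The arguments are two-dimensional, and it is natural to ask whether the exponent $2$ persists in higher dimensions.

The general existence theorems in higher dimensions give the exponent $1$. In \cite{Vit}, C.~Viterbo obtained a linear lower bound for compactly supported Hamiltonian diffeomorphisms of $\R^{2n}$. The proofs of the Conley conjecture by Salamon--Zehnder \cite{SaZ}, Hingston \cite{Hin} and Ginzburg \cite{Gin} produce one orbit for each large prime period, that is, growth of order $k/\log k$. For recent growth results of this order for Reeb flows see Fernandes--Pering \cite{FeP}.

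On $\CP^d$ an irrational rotation has only $d+1$ periodic points. Hofer and Zehnder \cite{HoZ} conjectured that any additional fixed point forces infinitely many periodic orbits. In \cite{She}, E.~Shelukhin proved the homological form of this conjecture for monotone manifolds with semisimple quantum homology. In \cite{All2}, S.~Allais gave a proof for $\CP^d$ by generating functions; see also \cite{CGG} and \cite{BaX}. Shelukhin's argument shows that the homological count of fixed {\it points} of $\vf^p$ is at least linear in the prime $p$. A single orbit already has $p$ points, so the resulting bound for $N_\vf(k)$ is again of order $k/\log k$. We know of no earlier superlinear bound under the hypotheses of Theorems 1.2 and 1.5 below in dimension greater than two.

We prove five theorems. The first is the Hofer--Zehnder dichotomy with growth exponent $2$.

\medskip
{\bf Theorem 1.2.} {\it Let $\vf$ be a non-degenerate Hamiltonian diffeomorphism of $\CP^d$, $d\ge1$. Then either $\vf$ has exactly $d+1$ periodic points, or
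\begin{equation}\label{1.1}
\liminf_{k\to\infty}\frac{N_\vf(k)\log k}{k^2}>0.
\end{equation}
If $\vf$ has more than $d+1$ fixed points, there is $c>0$ such that $n_\vf(p)\ge cp$ for all large primes $p$.}

\medskip
In the next two theorems, $C_*(\vf,x;\F)$, $i(\vf,x)$ and $\tilde a(\vf,x)$ denote the local homology, the fixed point index and the augmented action of an isolated fixed point. They are recalled in Section 2.

\medskip
{\bf Theorem 1.3.} {\it Let $\vf$ be a Hamiltonian diffeomorphism of $\CP^d$ with finitely many fixed points, and suppose that $\sum_x\dim C_*(\vf,x;\Q)>d+1$. Then there is $c>0$ such that for every large prime $p$ either $n_\vf(p)=\infty$ or
$$\sum_y\dim C_*(\vf^p,y;\F_p)\ge cp,$$
where the sum contains one point $y$ from each orbit of minimal period $p$.}

\medskip
{\bf Theorem 1.4.} {\it Let $\vf$ be a Hamiltonian diffeomorphism of $\CP^d$ with finitely many fixed points. Suppose that for some real number $\rho$, which is not the augmented action of a fixed point,
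\begin{equation}\label{1.2}
\sum_{\tilde a(\vf,x)<\rho}i(\vf,x)\notin\{0,d+1\}.
\end{equation}
Then there is $c>0$ such that $n_\vf(p)\ge cp$ for all large primes $p$, and (\ref{1.1}) holds. The hypothesis is satisfied if some non-degenerate fixed point shares its augmented action with no other fixed point.}

\medskip
{\bf Theorem 1.5.} {\it Let $\vf\ne\id$ be a compactly supported Hamiltonian diffeomorphism of $\R^{2n}$. There is $c>0$ such that, for every large prime $p$, the orbits of minimal period $p$ have at least $cp$ distinct non-zero actions. In particular
$$\liminf_{k\to\infty}\frac{A_\vf(k)\log k}{k^2}>0.$$}

{\bf Theorem 1.6.} {\it In Theorem 1.5, suppose moreover that some non-zero action of a fixed point is isolated among such actions, and is attained by exactly one fixed point, which is non-degenerate. Then
$$\limsup_{k\to\infty}\frac{A_\vf(k)}{k^2}>0.$$}

{\bf Remark 1.7.} The exponent in Theorems 1.5 and 1.6 cannot be raised. Take $H=h(\pi|z|^2)$, where $h=0$ on $[1,\infty)$, $-1<h'<0$ on $[0,1)$, and $h'$ has finitely many intervals of strict monotonicity in $[0,1]$. Both theorems apply. Apart from the origin, the orbits of non-zero action and period $l$ fill the spheres on which $lh'\in\Z\setminus\{0\}$, and the action is constant on each sphere. Hence $A_\vf(k)=O(k^2)$.

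Our results fall short of a full quadratic bound in two respects. The logarithm is removed only in Theorem 1.6, and only along a sequence of periods. For degenerate maps of $\CP^d$ which do not satisfy (\ref{1.2}), orbits are counted with homological multiplicity. We make no claim about other closed symplectic manifolds.

\medskip
The idea of counting degenerate orbits through distinct critical values comes from W.~Wang's work \cite{Wan} on closed geodesics. There, following Rademacher \cite{Rad}, a class of infinite Fadell--Rabinowitz order in the equivariant cohomology of a pair forces critical levels, and their carriers are compared through the ratio of mean index to length. Here the analogue of the circle is the group $\Z_p$ of time shifts, and that of the ratio is the augmented action of Ginzburg and G\"urel \cite{GiG}. On $\CP^d$ we show that the finite bars of $\vf$ account for linearly many, in $p$, independent classes of infinite order, while a non-degenerate orbit of period $p$ can support only boundedly many of them.

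Several ingredients are due to others. Combining Smith theory with a uniform bound on bars is Shelukhin's idea \cite{She}. Proposition 3.3 is classical; its Floer-theoretic form, with invariants, was proved by Shelukhin and Zhao \cite{ShZ} for aspherical and exact manifolds. The projective model and the description of its fixed sets are taken from Allais \cite{All2}. Lemma 2.3 adapts arguments of Ostrover \cite{Ost} and Usher \cite{Ush}. For convex billiards, lower bounds linear in $p$ were obtained from equivariant cohomology by Farber--Tabachnikov \cite{FaT} and Karasev \cite{Kar}.

Throughout, $p$ is an odd prime, $\F_p$ is the field with $p$ elements, and $\F$ is an arbitrary field. The dimension of a graded vector space is its total dimension. We shall use the consequence
\begin{equation}\label{1.3}
\sum_{p\le k}p\sim\frac{k^2}{2\log k}
\end{equation}
of the prime number theorem.

\section{Critical point theory for periodic orbits}

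We set up two finite-dimensional variational problems with cyclic symmetry, following \cite{Cha}, \cite{Vit}, \cite{Giv}, \cite{The}, \cite{All1} and \cite{All2}.

Let $V=\C^r$ with its real scalar product, and let $i\nabla H$ be the Hamiltonian vector field of $H$. We consider smooth compactly supported Hamiltonians, and homogeneous Hamiltonians $\pi|z|^2h([z])$ with $h$ smooth on $\CP^{r-1}$. A {\it step} is a map $\sigma$ obtained by following such a flow for so short a time that $\sigma-\id$ has Lipschitz constant less than $1/2$. A step has a generating function $f$, determined by
\begin{equation}\label{2.1}
\sigma(z)-z=i\nabla f\Big(\frac{z+\sigma(z)}2\Big).
\end{equation}
We normalize $f$ to have compact support in the first case, and to satisfy $f(\lambda w)=|\lambda|^2f(w)$ for $\lambda\in\C$ in the second. If a family of steps $\sigma_s$ is generated by Hamiltonians $K_s$, then
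\begin{equation}\label{2.2}
\partial_sf_s\Big(\frac{z+\sigma_s(z)}2\Big)=K_s(\sigma_s(z)).
\end{equation}

Let $m$ be odd and $|\theta|<\pi$. The unitary map
$$S_\theta(w_1,\ldots,w_m)=(w_2,\ldots,w_m,e^{i\theta}w_1)$$
of $V^m$ does not have the eigenvalue $-1$. Let $w_\alpha$ be the component of $w$ in the eigenspace of $e^{i\alpha}$, $|\alpha|<\pi$. The quadratic form $Q_\theta(w)=\sum_\alpha\tan(\alpha/2)|w_\alpha|^2$ satisfies (\ref{2.1}) for $S_\theta$. Given steps $\sigma_1,\ldots,\sigma_m$, put
\begin{equation}\label{2.3}
F^\theta(w)=\sum_{j=1}^mf_j(w_j)-Q_\theta(w).
\end{equation}
We omit $\theta$ when it is zero.

\medskip
{\bf Lemma 2.1.} {\it The critical points of $F^\theta$ correspond bijectively to the solutions of $\sigma_m\cdots\sigma_1(z_1)=e^{i\theta}z_1$. For smooth steps and $\theta=0$, non-degenerate critical points correspond to non-degenerate fixed points.}

\medskip
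{\bf Proof.} Put $\sigma=\sigma_1\times\cdots\times\sigma_m$. Each $w\in V^m$ can be written uniquely as $\frac12(z+\sigma z)$ and as $\frac12(z'+S_\theta z')$. By (\ref{2.1}), $i\nabla F^\theta(w)=2(z'-z)$. So $w$ is critical if and only if $\sigma z=S_\theta z$, which is the stated equation together with $z_{j+1}=\sigma_j(z_j)$ for $j<m$. Linearizing gives the second assertion. \hb

\medskip
We first treat a compactly supported $\vf$ on $V=\C^n$. Let $B$ be a closed ball containing the support of every $H_s$. Choose a compactly supported Hamiltonian $K$ whose time-one map $\psi$ satisfies $\psi(B)\cap B=\emptyset$, and put
$$e=\max|K|,\qquad D=4e+1.$$
Take $m_1$ so large that the flows of $H$ and $K$ give steps on all time intervals of length at most $1/m_1$. Form a block of $m=2m_1+1$ steps, consisting of the $m_1$ consecutive steps of $\vf$ followed by $m_1+1$ identity maps. For odd $k$, let $F_k$ be the function (\ref{2.3}) of this block repeated $k$ times.

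Write $V^{km}=V\oplus E_k$, where $V$ is the diagonal and $E_k$ is its orthogonal complement. The form $Q$ has kernel $V$ and is non-degenerate on $E_k$. The function $F_k+Q$ is bounded and has bounded gradient. It vanishes when the $E_k$-component is bounded and the $V$-component is large. Hence $F_k$ extends smoothly to
$$X_k=S^{2n}\times E_k,\qquad S^{2n}=V\cup\{\infty\},$$
and its derivative along $E_k$ has norm at least $1$ outside a compact set. The usual deformation lemmas therefore apply.

The critical points of $F_k$ are the fixed points of $\vf^k$, with their actions as critical values, and the point $(\infty,0)$, with value $0$. The critical values form a compact set of measure zero. The map $S^m$ generates an action of $\Z_k$ on $X_k$ which preserves $F_k$. Its fixed set is a copy of $X_1$, and
\begin{equation}\label{2.4}
F_k|_{X_1}=kF_1.
\end{equation}
For $\ep=\pm1$ put $X_k^{\ep,t}=\{\ep F_k<t\}$. If $t$ is a regular value of $\ep F_k$, then $H_*(X_k,X_k^{\ep,t};\Z)$ is finitely generated, since the critical set is compact.

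\medskip
{\bf Lemma 2.2.} (cf. \cite{Vit}) {\it If $\vf\ne\id$, there are $\ep=\pm1$ and $c_0>0$ such that $H_*(X_1,X_1^{\ep,t};\Q)\ne0$ for $0<t<c_0$.}

\medskip
{\bf Proof.} Let $c(1,F_1)\le c(\mu,F_1)$ be Viterbo's minimax values of the generators $1,\mu$ of $H^*(S^{2n};\Q)$. We use two facts from Section 2 of \cite{Vit}. First, $c(\mu,-F_1)=-c(1,F_1)$. Second, if the two values coincide, then the pull-back of $\mu$ is non-zero on every neighborhood of the critical set.

The critical set is homeomorphic to $Z=\Fix(\vf)\cup\{\infty\}$. Its projection to $S^{2n}$ agrees with the inclusion of $Z$ outside $B$, so the two maps are joined by a linear homotopy. As $Z\ne S^{2n}$, the projection is null-homotopic on the critical set, and hence on a neighborhood of it. Thus $c(1,F_1)<c(\mu,F_1)$, and $c_0=c(\mu,\ep F_1)>0$ for one choice of $\ep$.

For $t<c_0$, the non-zero class of $H^*(X_1,X_1^{\ep,-\infty})$ given by $\mu$ vanishes on $(X_1^{\ep,t},X_1^{\ep,-\infty})$. Here $-\infty$ denotes a sufficiently negative level. So the class comes from $H^*(X_1,X_1^{\ep,t})$. \hb

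\medskip
{\bf Lemma 2.3.} {\it For every odd $k$, $\ep=\pm1$ and $t>0$, the map
$$H_*(X_k,X_k^{\ep,t};\F)\to H_*(X_k,X_k^{\ep,t+D};\F)$$
is zero. Consequently, if $H_*(X_k,X_k^{\ep,t};\F)\ne0$, then $\ep F_k$ has a critical value in $[t,t+D]$.}

\medskip
{\bf Proof.} For $0\le s\le1$, define $G_s$ by (\ref{2.3}) after two changes in the list of $km$ steps. Replace the last $m_1+1$ identity maps by the consecutive steps of $\psi$. Run each step of $\vf$ for only the fraction $s$ of its time. By (\ref{2.2}),
\begin{equation}\label{2.5}
|G_1-F_k|\le e,\qquad |G_0+Q|\le e.
\end{equation}

The composition of the steps is $\psi\circ\chi_s$, with $\chi_s$ supported in $B$. Since $\psi$ displaces $B$, every fixed point of this map lies outside $B$. There the shortened steps are the identity and their generating functions vanish. Hence the critical points and critical values of $G_s$ do not depend on $s$.

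Choose regular values $c_1,c_2$ of $\ep G_s$ with $t+e\le c_1$ and $c_1+2e\le c_2\le t+3e+1$. An isotopy of $X_k$ carries the two sublevels $\{\ep G_1<c_j\}$ simultaneously onto the sublevels $\{\ep G_0<c_j\}$. By (\ref{2.5}),
\begin{gather*}
X_k^{\ep,t}\subset\{\ep G_1<c_1\}\subset\{\ep G_1<c_2\}\subset X_k^{\ep,t+D},\\
\{\ep G_0<c_1\}\subset\{-\ep Q<c_1+e\}\subset\{\ep G_0<c_2\}.
\end{gather*}
Thus the map in question factors through $H_*(X_k,\{-\ep Q<c_1+e\})$. This group is zero because $c_1+e>0$. If $[t,t+D]$ contains no critical value, the same map is also an isomorphism, which proves the last assertion. \hb

\medskip
Now let $\vf$ be generated by $h_s$ on $\CP^d$, where a line has area $1$. Let $\Phi_s$ be the flow of $\pi|z|^2h_s([z])$ on $V=\C^{d+1}$, and put $\Phi=\Phi_1$. A real number $t$ is an {\it action} of $y=[z]\in\Fix(\vf^k)$ if $\Phi^k(z)=e^{2\pi it}z$. The actions of $y$ form one coset of $\Z$.

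Choose an odd $m$ so large that
$$\sigma_{j,t}=e^{-2\pi it/m}\,\Phi_{j/m}\Phi_{(j-1)/m}^{-1},\qquad 1\le j\le m,\quad -1\le t\le3,$$
are steps. For odd $k$ and $-k\le t\le3k$, let $F_{k,t}$ be the function (\ref{2.3}) of the block $\sigma_{1,t/k},\ldots,\sigma_{m,t/k}$ repeated $k$ times. By (\ref{2.2}), $\partial_tF_{k,t}<0$ away from the origin. Hence the open sets
$$Y_k^t=\{[w]\in{\bf P}(V^{km})\mid F_{k,t}(w)<0\}$$
are the sublevels of a $C^1$ function. By Lemma 2.1, its critical points at level $t$ correspond to the fixed points of $\vf^k$ with action $t$. The map $S^m$ generates an action of $\Z_k$ which preserves every $Y_k^t$ and permutes the critical points as $\vf$ does.

Suppose that $\Fix(\vf^k)$ is finite. For $a<b$ which are not actions, put
$$W_k(a,b)=H_*(Y_k^b,Y_k^a;\F).$$
If $y$ has action $t$ and $[w]$ is the corresponding critical point, put
$$C_*(\vf^k,y,t;\F)=H_*(Y_k^t\cup\{[w]\},Y_k^t;\F).$$
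For small $\delta>0$, inclusions induce a $\Z_k$-equivariant isomorphism
\begin{equation}\label{2.6}
W_k(t-\delta,t+\delta)\cong\bigoplus_yC_*(\vf^k,y,t;\F),
\end{equation}
where $y$ runs over the fixed points of action $t$.

Up to a shift of degrees, these groups do not depend on the decomposition into steps, and they are defined for all real actions by taking more steps. We need the following results of Allais. Their Floer-theoretic counterparts are in \cite{GiG} and \cite{She}.

\medskip
{\bf Proposition 2.4.} (\cite{All1}, \cite{All2}) {\it Suppose that $\Fix(\vf^k)$ is finite.

(i) Up to an even shift of degrees, $C_*(\vf^k,y,t;\F)$ does not depend on the action $t$ of $y$. We write $C_*(\vf^k,y;\F)$ for it. It is one-dimensional if $y$ is non-degenerate. The corresponding integral group is finitely generated. Its Euler characteristic is the fixed point index $i(\vf^k,y)$, up to a sign independent of $y$.

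(ii) There is a graded barcode, whose endpoints are actions, with the following property. The space $W_k(a,b)$ has a basis consisting of the bars which begin in $(a,b)$ and contain $b$, and of the bars which contain $a$ and end in $(a,b)$, the latter with degree raised by one. For $a\le a'$ and $b\le b'$, the map $W_k(a,b)\to W_k(a',b')$ preserves the common basis elements and annihilates the others.

(iii) The barcode is invariant under raising actions by $1$ and degrees by $2d+2$. There is one infinite bar in each degree of one parity, and there are no other infinite bars. Ordered by degree, their initial points satisfy $c_j\le c_{j+1}$ and $c_{j+d+1}=c_j+1$.

(iv) Every finite bar has length at most $1$.

(v) For $x\in\Fix(\vf)$, the numbers $\dim C_*(\vf^p,x;\F_p)$ are bounded as $p$ runs over the primes for which $\Fix(\vf^p)$ is finite.

(vi) Let $\Delta(y,t)$ be the mean index of the capped orbit of $y$ with action $t$, so that $\Delta(y,t+1)=\Delta(y,t)+2d+2$. After a common shift of degrees, $C_q(\vf^k,y,t;\F)=0$ whenever $|q-\Delta(y,t)|>d$. The {\rm augmented action}
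$$\tilde a(\vf^k,y)=t-\frac{\Delta(y,t)}{2d+2}$$
is constant along orbits of $\vf$, and $\tilde a(\vf^k,x)=k\,\tilde a(\vf,x)$ for $x\in\Fix(\vf)$.}

\medskip
By (\ref{2.6}) and (i)--(iii), if $K(\F)$ is the number of finite bars of $\vf$ modulo translation by $\Z$, then
\begin{equation}\label{2.7}
\sum_{x\in\Fix(\vf)}\dim C_*(\vf,x;\F)=d+1+2K(\F).
\end{equation}

{\bf Lemma 2.5.} (cf. \cite{All2}) {\it Let $0<a<1$, and suppose that $pa$ is not an action of $\vf^p$. Then the homology of the $\Z_p$-fixed part of the pair $(Y_p^{pa+p},Y_p^{pa})$ is isomorphic to}
$$\bigoplus_{|q|\le(p-1)/2}W_1\Big(a+\frac qp,\ a+1+\frac qp\Big).$$

{\bf Proof.} No number $a+q/p$ with $q\in\Z$ is an action of $\vf$, since otherwise $pa+q$ would be an action of $\vf^p$.

The fixed set in ${\bf P}(V^{pm})$ is the disjoint union of the projective spaces of
$$V_\theta=\{w\mid w_{j+m}=e^{i\theta}w_j\},\qquad \theta=2\pi q/p,\quad |q|\le(p-1)/2.$$
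Identify $V_\theta$ with $V^m$ by the first $m$ coordinates. The cyclic shift becomes $S_\theta$, and squared norms are multiplied by $p$. The generating functions are invariant under multiplication by $e^{i\theta}$. Hence $F_{p,ps}$ restricts to $pF^\theta_{1,s}$.

For $s=a$ and $s=a+1$ consider the families
$$F^{\lambda\theta}_{1,\,s+(1-\lambda)q/p},\qquad 0\le\lambda\le1.$$
They are defined because $|\theta|<\pi$. By Lemma 2.1, such a function has a non-zero critical point only if $s+q/p$ is an action of $\vf$. So $0$ is a regular value of each of them on the unit sphere. For each $\lambda$ the two functions have disjoint zero sets there. The pairs of negative sets at $\lambda=1$ and $\lambda=0$ are therefore isotopic. \hb

\section{Index theory for cyclic group actions}

This section contains the equivariant topology which we need. Let $G=\Z_p$, with generator $g$. Coefficients are in $\F_p$ until Proposition 3.4.

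Let $X$ be a finite-dimensional smooth $G$-manifold and $A\subset X$ an invariant open subset, with $\dim H^*(X,A)<\infty$. Fix a generator $\eta$ of $H^2(BG)$. It acts on the Borel cohomology $H^*_G(X,A)$.

\medskip
{\bf Definition 3.1.} (cf. \cite{FaR}, \cite{Rad}) {\it The {\rm order} of $z\in H_G^*(X,A)$ is the least $j\ge0$ with $\eta^jz=0$, and is infinite if there is no such $j$. We put
$$r(X,A)=\dim H_G^N(X,A),\qquad N>\dim X+1.$$
For a finite-dimensional $\F_p[G]$-module $M$, let $b(M)$ be the number of Jordan blocks of $g$ on $M$.}

\medskip
Proposition 3.3 shows that $r(X,A)$ does not depend on $N$, and that it counts the independent classes of infinite order in each large degree.

\medskip
{\bf Lemma 3.2.} {\it (i) If $0\to M'\to M\to M''\to0$ is exact, then
$$\max\{b(M'),b(M'')\}\le b(M)\le b(M')+b(M'').$$

(ii) We have $b(M)\le\dim M$, and $M$ and its dual have the same value of $b$.

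(iii) If $M$ is the direct sum of $p$ subspaces of dimension $l$ which are permuted cyclically by $g$, then $b(M)=l$.

(iv) For every $j$, $\dim H^j(G;M)\le b(M)$.}

\medskip
{\bf Proof.} The operator $g-1$ is nilpotent, so
$$b(M)=\dim\ker(g-1)=\dim{\rm coker}(g-1).$$
This gives (ii) and (iii), and (i) follows from the snake lemma. For (iv) we may assume that $M=\F_p[u]/(u^l)$, with $u=g-1$ and $l\le p$. The periodic resolution has differentials $u$ and $u^{p-1}$, and each of its cohomology groups has dimension at most one. \hb

\medskip
{\bf Proposition 3.3.} (cf. \cite{Bor}, \cite{ShZ}) {\it Every non-zero class of $H^N_G(X,A)$ with $N>\dim X+1$ has infinite order, and}
\begin{equation}\label{3.1}
\dim H_*(X^G,A^G)=r(X,A)\le b\big(H_*(X,A)\big).
\end{equation}

{\bf Proof.} The action is free off the fixed set. Hence, for $N>\dim X+1$, restriction gives an isomorphism
$$H^N_G(X,A)\cong H_G^N(X^G,A^G)=\bigoplus_jH^j(X^G,A^G)\otimes H^{N-j}(BG).$$
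Each $H^l(BG)$ is one-dimensional, and multiplication by $\eta$ is injective on $H^*(BG)$. This proves the first assertion and the equality in (\ref{3.1}).

The Serre spectral sequence of the Borel construction has the $E_2$-term $H^l(G;H^j(X,A))$. By Lemma 3.2, its part of total degree $N$ has dimension at most $\sum_jb(H_j(X,A))$. \hb

\medskip
For composite periods we use the Lefschetz formula instead.

\medskip
{\bf Proposition 3.4.} {\it Let $k$ be odd and let $kt>0$ be a regular value of the function $\ep F_k$ of Section 2. If $\chi(X_1,X_1^{\ep,t})\ne0$, then $H_*(X_k,X_k^{\ep,kt};\Q)\ne0$.}

\medskip
{\bf Proof.} The critical points above the level $kt$ form a compact set. By equivariant Morse theory \cite{Was}, a small invariant perturbation near this set shows that $(X_k,X_k^{\ep,kt})$ has the equivariant homotopy type of a relative $\Z_k$-CW complex with finitely many cells. By the Hopf trace formula, the alternating trace of the generator of $\Z_k$ on its rational homology equals the Euler characteristic of the fixed pair. By (\ref{2.4}) this is $\chi(X_1,X_1^{\ep,t})$. \hb

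\section{Proof of the main theorems}

We start with $\CP^d$. The following estimate is the main step.

\medskip
{\bf Lemma 4.1.} {\it Suppose that $\Fix(\vf^p)$ is finite, and let $\F=\F_p$. Put
$$\Sigma_p=\sum_y\dim C_*(\vf^p,y;\F_p),$$
where the sum contains one point $y$ from each orbit of $\vf$ of minimal period $1$ or $p$. Let $\beta_1,\ldots,\beta_K$ be the lengths of the finite bars of $\vf$ modulo translation by $\Z$. Then}
\begin{equation}\label{4.1}
\Sigma_p\ge d+1+\sum_{j=1}^K(p\beta_j-1).
\end{equation}

{\bf Proof.} Choose $a\in(0,1)$ such that $T=pa$ is not an action of $\vf^p$. Then no point of $T+\Z$ is an action of $\vf^p$. We estimate
$$r=r(Y_p^{T+p},Y_p^T)$$
from both sides.

\medskip
{\bf Claim 1.} {\it We have $r\ge p(d+1)+2\sum_{j=1}^K(p\beta_j-1)$.}

\medskip
If $s$ is not an action of $\vf$, let $\nu(s)$ be the number of finite bars of $\vf$ containing $s$. This function has period $1$. By Proposition 2.4 (iv), each finite bar containing $s$ ends in $(s,s+1)$, and each finite bar containing $s+1$ begins there. Exactly $d+1$ infinite bars begin in $(s,s+1)$. Thus
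$$\dim W_1(s,s+1)=d+1+2\nu(s).$$
Proposition 3.3 and Lemma 2.5 now give
$$r=p(d+1)+2\sum_{|q|\le(p-1)/2}\nu\Big(a+\frac qp\Big).$$
The numbers $a+q/p$ represent all classes of $(a+\frac1p\Z)/\Z$. So the translates of the $j$-th bar contribute to the last sum the number of points of $a+\frac1p\Z$ in that bar. This number is at least $p\beta_j-1$, and Claim 1 follows.

\medskip
{\bf Claim 2.} {\it For $s=T$ and $s=T+p-1$ we have $b(W_p(s,s+1))\le\Sigma_p$.}

\medskip
Each fixed point of $\vf^p$ has exactly one action in $(s,s+1)$. Subdivide this interval so that each part contains at most one action. The exact sequences of the resulting triples are $\Z_p$-equivariant. By Lemma 3.2 (i), $b(W_p(s,s+1))$ is at most the sum of the values of $b$ on the modules (\ref{2.6}).

The $p$ summands belonging to an orbit of minimal period $p$ are permuted cyclically. By Lemma 3.2 (iii), together they contribute the dimension of just one of them. A fixed point $x$ of $\vf$ contributes at most $\dim C_*(\vf^p,x;\F_p)$. This proves Claim 2.

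\medskip
{\bf Claim 3.} {\it We have $r\le2\Sigma_p+(p-2)(d+1)$.}

\medskip
Put $M=W_p(T,T+p)$. Let $M_1\subset M_2\subset M$ be the images of $W_p(T,T+1)$ and $W_p(T,T+p-1)$. They are $\Z_p$-submodules. The module $M_1$ is a quotient of $W_p(T,T+1)$, and $M/M_2$ embeds in $W_p(T+p-1,T+p)$. By Claim 2,
\begin{equation}\label{4.2}
b(M_1)\le\Sigma_p,\qquad b(M/M_2)\le\Sigma_p.
\end{equation}

Since $M/M_1$ embeds in $W_p(T+1,T+p)$, the module $M_2/M_1$ is the image of
$$W_p(T,T+p-1)\to W_p(T+1,T+p).$$
By Proposition 2.4 (ii), this image has a basis formed by two kinds of bars of $\vf^p$:
\begin{itemize}
\item those which begin in $(T+1,T+p-1)$ and contain $T+p$;
\item those which contain $T$ and end in $(T+1,T+p-1)$.
\end{itemize}
All of them have length greater than $1$. By Proposition 2.4 (iv), the second kind does not occur, and the first kind consists of infinite bars. Hence
\begin{equation}\label{4.3}
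b(M_2/M_1)\le\dim M_2/M_1=(p-2)(d+1).
\end{equation}
Claim 3 follows from (\ref{3.1}), (\ref{4.2}), (\ref{4.3}) and Lemma 3.2 (i).

\medskip
Claims 1 and 3 together give (\ref{4.1}). \hb

\medskip
{\bf Proof of Theorem 1.3.} The set of actions of $\vf$ is a finite union of cosets of $\Z$. Let $\delta>0$ be the least distance between two distinct actions. By universal coefficients,
$$\dim C_*(\vf,x;\F_p)\ge\dim C_*(\vf,x;\Q).$$
Hence (\ref{2.7}) shows that $\vf$ has a finite bar over $\F_p$ for every $p$. Every finite bar has length at least $\delta$.

Let $p>1/\delta$ and suppose that $n_\vf(p)<\infty$. Then $\Fix(\vf^p)$ is finite, and Lemma 4.1 gives $\Sigma_p\ge p\delta$. By Proposition 2.4 (v), the fixed points of $\vf$ contribute to $\Sigma_p$ an amount bounded independently of $p$. So the theorem holds with any $0<c<\delta$. \hb

\medskip
{\bf Proof of Theorem 1.2.} Each iterate of $\vf$ has finitely many fixed points, and all local homology groups are one-dimensional. By (\ref{2.7}) there are at least $d+1$ fixed points. If there are more, Theorem 1.3 gives $n_\vf(p)\ge cp$ for all large primes $p$. Then (\ref{1.1}) follows from (\ref{1.3}).

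In general, if $\vf$ has more than $d+1$ periodic points, then some iterate $\vf^l$ has more than $d+1$ fixed points. So (\ref{1.1}) holds for $\vf^l$. An orbit of $\vf$ splits into at most $l$ orbits of $\vf^l$, and therefore
$$N_\vf(lk)\ge\frac1l\,N_{\vf^l}(k).$$
As $N_\vf$ is non-decreasing, (\ref{1.1}) holds for $\vf$. \hb

\medskip
{\bf Proof of Theorem 1.4.} Let $I$ be an open interval around $\rho$ which contains no augmented action of a fixed point. Let $J$ be the sum in (\ref{1.2}). The sum of all fixed point indices is $\chi(\CP^d)=d+1$. Take a prime
$$p>|J|+d+1.$$
We may assume that $\Fix(\vf^p)$ is finite, since otherwise $n_\vf(p)=\infty$.

\medskip
{\bf Claim.} {\it Every interval $[u,u+2]\subset pI$ contains the augmented action of a fixed point of $\vf^p$.}

\medskip
Suppose that $[u,u+2]$ contains none. Split $\Fix(\vf^p)$ into the set $Z_-$ where $\tilde a<u$ and the set $Z_+$ where $\tilde a>u+2$.

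By (\ref{2.6}), the endpoints at level $t$ of the barcode of $\vf^p$ form a basis of $\bigoplus_yC_*(\vf^p,y,t;\Q)$. Here a bar of degree $q$ has its initial point in degree $q$ and its terminal point in degree $q+1$. Call $t-q/(2d+2)$ the {\it height} of an element of level $t$ and degree $q$. By Proposition 2.4 (vi), elements coming from $Z_-$ have height less than $u+\frac12$, and those coming from $Z_+$ have height greater than $u+\frac32$. Thus the endpoints are divided into two classes, and heights in different classes differ by more than $1$.

By Proposition 2.4 (iv), the heights of the two endpoints of a finite bar differ by less than $1$. By Proposition 2.4 (iii), the heights of the initial points of any two infinite bars differ by at most $1$. So one of the two classes contains no initial point of an infinite bar, and consists of pairs of endpoints of finite bars. The two members of a pair have degrees of opposite parity. Translation by $\Z$ preserves heights and parities. Counting modulo translation and using Proposition 2.4 (i), we get
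\begin{equation}\label{4.4}
\sum_{y\in Z_-}i(\vf^p,y)=0\qquad{\rm or}\qquad\sum_{y\in Z_+}i(\vf^p,y)=0.
\end{equation}

The points of an orbit of minimal period $p$ have the same index and the same augmented action. Such an orbit therefore contributes a multiple of $p$ to (\ref{4.4}). For $x\in\Fix(\vf)$ we have the congruence $i(\vf^p,x)\equiv i(\vf,x)\pmod p$, see \cite{Dol}. Moreover $x\in Z_-$ if and only if $\tilde a(\vf,x)<\rho$. So (\ref{4.4}) gives $J\equiv0$ or $J\equiv d+1\pmod p$. By the choice of $p$ this contradicts (\ref{1.2}), and the claim is proved.

\medskip
No fixed point of $\vf$ has its augmented action for $\vf^p$ in $pI$. Hence the claim yields at least $p|I|/3-1$ orbits of minimal period $p$ with distinct augmented actions. Now (\ref{1.1}) follows from (\ref{1.3}).

Finally, suppose that a non-degenerate fixed point is alone at its augmented action. The sums (\ref{1.2}) for $\rho$ just below and just above that value differ by $1$. As $d+1\ge2$, they cannot both belong to $\{0,d+1\}$. \hb

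\medskip
We turn to $\R^{2n}$. Recall that the constant $D$ of Lemma 2.3 does not depend on the period.

\medskip
{\bf Lemma 4.2.} {\it Let $k$ be odd and let $I\subset(0,\infty)$ be a bounded open interval. Suppose that $H_*(X_k,X_k^{\ep,T};\F)\ne0$ for every regular value $T\in kI$ of $\ep F_k$. Then $\ep F_k$ has at least $k|I|/(D+1)-1$ critical values in $kI$.}

\medskip
{\bf Proof.} Every interval $[T,T+D]\subset kI$ contains a critical value. This is clear if $T$ is critical, and otherwise it follows from Lemma 2.3. There are at least $k|I|/(D+1)-1$ disjoint intervals of this form. \hb

\medskip
{\bf Proof of Theorem 1.5.} Take $\ep$ and $c_0$ from Lemma 2.2. The critical values of $\ep F_1$ form a closed set of measure zero. So there is an open interval $I\subset(0,c_0)$ which contains none of them. For $t\in I$, the finitely generated group $H_*(X_1,X_1^{\ep,t};\Z)$ has positive rank. Thus
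$$H_*(X_1,X_1^{\ep,t};\F_p)\ne0\qquad\text{for every }p.$$

Let $T\in pI$ be a regular value of $\ep F_p$. By (\ref{2.4}), the fixed part of the pair $(X_p,X_p^{\ep,T})$ is $(X_1,X_1^{\ep,T/p})$. By Proposition 3.3, the pair carries a class of infinite order and $H_*(X_p,X_p^{\ep,T};\F_p)\ne0$. Lemma 4.2 gives at least $p|I|/(D+1)-1$ critical values of $\ep F_p$ in $pI$.

Each of them is $\ep$ times the non-zero action of a fixed point of $\vf^p$. This point is not fixed by $\vf$, by (\ref{2.4}) and the choice of $I$. Hence it has minimal period $p$. The estimate for $A_\vf$ follows from (\ref{1.3}). \hb

\medskip
{\bf Proof of Theorem 1.6.} Let $a\ne0$ be the action in the hypothesis, and let $\ep$ be its sign. By Lemma 2.1, $|a|$ is an isolated critical value of $\ep F_1$, attained at a single non-degenerate critical point. So $\chi(X_1,X_1^{\ep,t})$ changes by $\pm1$ as $t$ crosses $|a|$. It is therefore non-zero on an open interval $I\subset(0,\infty)$ with endpoint $|a|$.

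By Proposition 3.4 and Lemma 4.2, there is $c>0$ such that $\ep F_k$ has at least $ck$ critical values in $kI$ for all large odd $k$. Let $\alpha_l$ be the number of distinct non-zero actions of orbits of minimal period $l$, so that $A_\vf(k)=\sum_{l\le k}\alpha_l$. We may assume that all $\alpha_l$ are finite.

A fixed point of $\vf^k$ has a minimal period $l$ dividing $k$, and its action for $\vf^k$ is $k/l$ times its action for $\vf^l$. Hence $\sum_{l|k}\alpha_l\ge ck$ for all large odd $k$. Summing over odd $k\le L$, we obtain
\begin{equation}\label{4.5}
\sum_{l\le L}\frac{\alpha_l}{l}\ge\frac c5\,L\qquad\text{for all large }L.
\end{equation}
If $A_\vf(k)=o(k^2)$, partial summation gives
$$\sum_{l\le L}\frac{\alpha_l}l=\frac{A_\vf(L)}L+\sum_{l<L}\frac{A_\vf(l)}{l(l+1)}=o(L).$$
This contradicts (\ref{4.5}). \hb

\end{document}
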